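\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{Power-law bounds at the phase transition of the XY, Heisenberg and $O(4)$ models in dimension $d\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the magnetization of the nearest-neighbour spin $O(N)$ model, with $N\in\{2,3,4\}$ and $d\geq3$, is jointly H\"older continuous in the temperature and the external field, down to zero field and across the critical point. The phase transition is therefore continuous, with power-law upper bounds on the spontaneous magnetization, on the critical isotherm and on the effect of an ordered boundary at criticality. The energy is H\"older continuous as well. The main case is $d=3$. The proof adds a weak random anisotropy, which preserves Dunlop's correlation inequalities. An infrared bound for a quadratic function of the spin shows that this perturbation costs very little free energy.
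\end{abstract}

\section{Introduction}
Let $\T=\T_L^d$ be the torus of even side length $L$. At inverse temperature $\beta>0$ and in an external field $\mathbf h\in\mathbb R^N$, the spin $O(N)$ model is the following probability measure on configurations $\sigma:\T\to\mathbb S^{N-1}$:
\[
\mu_{\beta,\mathbf h}(d\sigma)=\frac1{Z_L(\beta,\mathbf h)}\exp\Big(\beta\sum_{x\sim y}\sigma_x\cdot\sigma_y+\sum_x\mathbf h\cdot\sigma_x\Big)d\sigma .
\]
Here $d\sigma$ is the product of the uniform probability measures. The cases $N=2$ and $N=3$ are the XY and Heisenberg models. The quantity $p_L(\beta,h)=|\T|^{-1}\log Z_L(\beta,\mathbf h)$ depends on the field only through $h=|\mathbf h|$, and it converges as $L\to\infty$ to a convex function $p(\beta,h)$, the pressure. The magnetization, the spontaneous magnetization and the critical point are
\[
M(\beta,h)=\partial_h^+p(\beta,h),\qquad m^*(\beta)=M(\beta,0),\qquad \beta_c=\inf\{\beta:m^*(\beta)>0\}.
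\]
Uniqueness at high temperature gives $\beta_c>0$. For $d\geq3$, the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} gives $\beta_c<\infty$. Han \cite{Han} recently carried this argument over to the heat kernel and to other positive definite kernels on the sphere.

The next question is how the order appears at $\beta_c$. One expects a continuous transition governed by power laws. Reflection positivity alone cannot prove this, since van Enter and Shlosman \cite{ES} found reflection positive $O(N)$-invariant interactions with a first-order transition.

For the Ising model, continuity of the magnetization at $\beta_c$ was proved by Aizenman and Fern\'andez \cite{AF} for $d\geq4$, and by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} for $d=3$. Continuity of the energy at all temperatures is due to Raoufi \cite{Raoufi}. These proofs use the switching lemma for random currents, and the last two give no rate. No such lemma is available for the Heisenberg model, for which the equality $m^*(\beta_c)=0$ on $\mathbb Z^3$ is recorded as open in \cite[remark after Theorem D]{Qiu}.

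In this paper we prove continuity, with a power-law rate, for $N=2,3,4$ in every dimension $d\geq3$.

\section{Main results}
Throughout, $d\geq3$, $N\in\{2,3,4\}$ and $\kappa=1/4000$. We fix a compact interval $I\subset(0,\infty)$ containing $\beta_c$ in its interior. The constants $c,C>0$ depend only on $d$ and $I$.

\begin{thm}\label{T1}
For all $\beta,\beta'\in I$ and $h,h'\geq0$,
\[
|M(\beta,h)-M(\beta',h')|\leq C\big(|\beta-\beta'|+|h-h'|\big)^\kappa .
\]
\end{thm}

The second result rules out a latent heat at every temperature. It also shows that the specific heat exponent, if it exists, is strictly less than $1$.

\begin{thm}\label{T2}
The function $\beta\mapsto p(\beta,0)$ is differentiable, and its derivative is $\kappa$-H\"older continuous on $I$.
\end{thm}

Let $\la\cdot\ra^{\rm ord}_{\Lambda_R,\beta}$ be the zero-field Gibbs measure on $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$, with all outside spins equal to $(1,0,\dots,0)$.

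\begin{thm}\label{T3}
We have $m^*(\beta_c)=0$. Moreover, for $h\geq0$ and $\beta\geq\beta_c$,
\[
M(\beta_c,h)\leq Ch^\kappa,\qquad m^*(\beta)\leq C(\beta-\beta_c)^\kappa ,
\]
and for all $\beta\in I$ and $R\geq1$,
\begin{equation}\label{arm}
\la\sigma_0^1\ra^{\rm ord}_{\Lambda_R,\beta}\leq m^*(\beta)+CR^{-\kappa}.
\end{equation}
\end{thm}

At $\beta_c$, (\ref{arm}) is a polynomial decay estimate. It is also a finite-size criterion: if the left side exceeds $CR^{-\kappa}$ for a single $R$, then the model is magnetized.

The value of $\kappa$ is not optimized, and it is far from the predicted exponents. The proof does not cover $N\geq5$, because we split the spin into two parts of dimension at most two. It does not cover the Villain-type interaction of \cite{Han} either, because Lemma \ref{edge} uses the form of the Hamiltonian. We make no claim about exponential decay for $\beta<\beta_c$.

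Let us explain the proof. Write $\sigma=(u,v)$, where $u$ and $v$ have one or two components each. By the inequalities of Dunlop \cite{Dunlop} and of Kunz, Pfister and Vuillermot \cite{KPV}, strengthening the couplings or fields of $u$ increases the correlations of $u$ and decreases those of $v$. Hence all models with parameters in a box of size $\delta$ lie between two extreme anisotropic models. If these two were close, the pressure would be almost affine on the box. They are not close in the ordered phase, where an arbitrarily small anisotropy turns the magnetization by a right angle.

To prevent this turn, we add a weak random field coupled to $|u|^2$. A small shift of its mean is then almost invisible, and for most shifts the two extreme models have nearly the same mean value of $|u|^2$. An integration by parts, a Cauchy--Schwarz inequality and the infrared bound transfer this closeness to the magnetization. Finally, the random field changes the pressure by much less than $\delta$. This is where the continuous symmetry is used: a pure phase can be rotated until $|u|^2$ has the same mean as under the uniform measure, and then the random field finds no large-scale order to act on.

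The rounding of a discontinuity by quenched disorder goes back to Imry and Ma \cite{IM} and Aizenman and Wehr \cite{AW}. The selection of a direction by a random field is studied in \cite{WNSL,Crawford}. The passage from nearest-neighbour correlations to distant ones is a quantitative relative of arguments of Lebowitz \cite{Leb} and of Messager, Miracle-Sol\'e and Pfister \cite{MMP}.

Section \ref{S3} contains the correlation inequalities and the infrared bounds. Section \ref{S4} studies the model with a random anisotropy. The three theorems are proved in Section \ref{S5}.

\section{Correlation Inequalities, Gaussian Domination and Infrared Bounds}\label{S3}
Fix $N_u,N_v\in\{1,2\}$ with $N_u+N_v=N$, and write
\[
\sigma=(u,v)\in\mathbb R^{N_u}\times\mathbb R^{N_v},\qquad r=|u|,\qquad s=|v|=\sqrt{1-r^2},\qquad w=r^2-N_u/N .
\]
Let $\theta$ and $\phi$ be the angles of $u$ and $v$, so that $u^1=r\cos\theta$ and $v^1=s\cos\phi$. The angle of a one-component vector takes values in $\{0,\pi\}$. Under the uniform measure, $r,\theta,\phi$ are independent and the angles are uniform.

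\begin{defn}
A \emph{split ferromagnet} on a finite graph is a probability measure proportional to
\[
\exp\Big(\sum_{x\sim y}\big(J^u_{xy}u_x\cdot u_y+J^v_{xy}v_x\cdot v_y\big)+\sum_x\big(h^u_xu^1_x+h^v_xv^1_x+W_x(r_x)\big)\Big)d\sigma ,
\]
where the couplings $J$ and the fields $h$ are non-negative and the $W_x$ are continuous. Two split ferromagnets $\la\cdot\ra^+$ and $\la\cdot\ra^-$ form an \emph{ordered pair} if they have the same $W_x$, and
\[
J^{u,+}\geq J^{u,-},\qquad h^{u,+}\geq h^{u,-},\qquad J^{v,+}\leq J^{v,-},\qquad h^{v,+}\leq h^{v,-}.
\]
\end{defn}

No sign condition is imposed on $W_x$. The first lemma is essentially known \cite{Dunlop,KPV,CC}.

\begin{lem}\label{couple}
For an ordered pair, there is a coupling $(r^+,r^-)$ of the two laws of $r$ such that $r^+\geq r^-$ at every site and, for every integer vector $a$,
\[
\la\cos(a\cdot\theta)\mid r^+\ra^+\geq\la\cos(a\cdot\theta)\mid r^-\ra^-\geq0,\qquad
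\la\cos(a\cdot\phi)\mid r^-\ra^-\geq\la\cos(a\cdot\phi)\mid r^+\ra^+\geq0 .
\]
\end{lem}

\begin{proof}
Given $r$, the fields $\theta$ and $\phi$ are independent XY or Ising ferromagnets. The first has couplings $J^u_{xy}r_xr_y$ and fields $h^u_xr_x$, and the second is analogous. Ginibre's inequalities \cite{Ginibre} state that in such a model all the functions $\cos(a\cdot\theta)$ have non-negative means and non-negative covariances.

It follows that the log-partition function of $\theta$ has non-negative mixed second derivatives in the variables $(r,J^u,h^u)$. The same holds for $\phi$ in the variables $(s,J^v,h^v)$. Since $s$ is a decreasing function of $r$, the densities $f^\pm$ of $r$ with respect to a common product measure satisfy
\[
f^+(r\vee r')f^-(r\wedge r')\geq f^+(r)f^-(r').
\]
By the Holley--Preston theorem \cite{Preston}, this condition gives a coupling with $r^+\geq r^-$. Ginibre's inequalities then give the remaining claims.
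\end{proof}

In particular, the means of $u^1_x$ and $u_x\cdot u_y$ are larger under $\la\cdot\ra^+$, and those of $v_x^1$ and $v_x\cdot v_y$ are smaller. Differentiating in $h^u_x$, we find that in every split ferromagnet
\begin{equation}\label{signs}
\Cov(u^1_x,u^1_y)\geq0\geq\Cov(u^1_x,v^1_y).
\end{equation}
If $N_u=2$, then $\la u^2_x\ra=0$, and expanding the exponential in monomials shows that $\la u^2_xu^2_y\ra\geq0$. Therefore
\begin{equation}\label{gmm}
g(x,y):=\la\cos(\theta_x-\theta_y)\ra\geq\la u_x\cdot u_y\ra\geq\la u^1_x\ra\la u^1_y\ra\geq0 .
\end{equation}

The next lemma will let us move along a path while adding the errors, instead of multiplying them.

\begin{lem}\label{CS}
For an ordered pair and any sites $x,y,z$,
\[
\big|g^+(x,y)g^-(x,z)-g^+(x,z)g^-(x,y)\big|^2\leq2\big(g^+(y,z)-g^-(y,z)\big).
\]
\end{lem}

\begin{proof}
Take independent samples $\sigma$ of $\la\cdot\ra^+$ and $\sigma'$ of $\la\cdot\ra^-$, and write $\theta=\alpha-\gamma$ and $\theta'=\alpha+\gamma$. If $N_u=2$, the a priori law of $(\theta_x,\theta_x')$ is obtained by taking $\alpha_x,\gamma_x$ independent and uniform on the circle. If $N_u=1$, it is obtained by choosing one of the sets $\{0,\pi\}$, $\{\pm\pi/2\}$ with equal probability, and then taking $\alpha_x,\gamma_x$ independent and uniform in that set. In both cases, the a priori integral of $F(\alpha)F(\gamma)$ is non-negative for every bounded real $F$. We have
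\[
J\cos(b\cdot\theta)+J'\cos(b\cdot\theta')=(J+J')\cos(b\cdot\alpha)\cos(b\cdot\gamma)+(J-J')\sin(b\cdot\alpha)\sin(b\cdot\gamma).
\]
Apply this to each edge term and field term of $u$. Because the pair is ordered, the resulting coefficients $J\pm J'$ are polynomials in the variables $r_x\pm r'_x$ with non-negative coefficients. Treat $v$ in the same way with the two samples exchanged, which produces the variables $s'_x\pm s_x$.

The differences $r_x-r'_x$ and $s'_x-s_x$ have the same sign, and the two samples have the same single-site weight. So a monomial in $r_x\pm r_x'$ and $s'_x\pm s_x$ integrates to zero if its total degree in the differences is odd, and is non-negative otherwise. Expanding the exponential of the doubled interaction, we conclude that $\la F(\alpha)F(\gamma)\ra\geq0$ in the doubled system.

Hence $B(a,b)=2\la\sin(a\cdot\alpha)\sin(b\cdot\gamma)\ra$ is a symmetric, non-negative definite kernel on integer vectors. Take $a=\mathbf 1_y-\mathbf 1_z$ and $b=\mathbf 1_y+\mathbf 1_z-2\cdot\mathbf 1_x$. Then
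\[
2\sin(a\cdot\alpha)\sin(b\cdot\gamma)=\cos(\theta_y-\theta_x+\theta'_x-\theta'_z)-\cos(\theta_x-\theta_z+\theta'_y-\theta'_x).
\]
Using the symmetry $\theta\mapsto-\theta$, we see that $B(a,b)$ is the expression inside the absolute value in the lemma. Also $B(a,a)=g^+(y,z)-g^-(y,z)$ and $B(b,b)\leq2$. The claim is now the inequality $B(a,b)^2\leq B(a,a)B(b,b)$.
\end{proof}

We turn to infrared bounds. From now on, $\beta$ ranges over a fixed compact neighbourhood of $I$ in $(0,\infty)$. We need Gaussian domination for the quadratic observable $w$. As in \cite{FILS,Han}, it comes from positivity of the coefficients in an expansion of the kernel. Here the positivity holds only up to an exponentially small error.

We treat two cases together, with $n_0$ a large constant:
\begin{equation}\label{cases}
f=\sigma^j,\quad(\Gamma,\varepsilon)=(1,0);\qquad\text{or}\qquad f=w,\quad(\Gamma,\varepsilon)=(n^2,2^{-n}),\quad n\geq n_0 .
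\end{equation}
We write $f_x=f(\sigma_x)$, and $\Delta$ for the lattice Laplacian.

\begin{lem}\label{GD}
In both cases of (\ref{cases}), and for every $\mathbf h$, there is a probability measure $\mu'$ such that $|\log(d\mu'/d\mu_{\beta,\mathbf h})|\leq C\varepsilon|\T|$ and, for every $\psi:\T\to\mathbb R$ with zero sum,
\[
\mu'\big(e^{\sum_x\psi_xf_x}\big)\leq\exp\big(C\Gamma\,\psi\cdot(-\Delta)^{-1}\psi\big).
\]
\end{lem}

\begin{proof}
For $f=\sigma^j$ and $\mu'=\mu_{\beta,\mathbf h}$, this is the Gaussian domination of \cite{FSS}.

Let $f=w$ and $b=\beta^2/n^2$. The $k$-th Taylor coefficient of $\omega\mapsto e^{\beta\omega-b\omega^2}$ is
\[
\sum_{0\leq j\leq k/2}\frac{(-b)^j\beta^{k-2j}}{j!\,(k-2j)!}.
\]
For $k\leq n$, the terms of this alternating sum are non-increasing in absolute value, so the sum is non-negative. Let $P$ be the Taylor polynomial of degree $n$. Cauchy's estimate on $|\omega|=2$ gives $P(\omega)e^{b\omega^2}=e^{\beta\omega}(1+O(2^{-n}))$ on $[-1,1]$. Define $\mu'$ by replacing each edge weight $e^{\beta\omega}$, where $\omega=\sigma_x\cdot\sigma_y$, with $P(\omega)e^{b\omega^2}$.

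Put $Q_x=\sigma_x\sigma_x^{\mathsf T}$, so that $|Q_x-Q_y|^2=2-2(\sigma_x\cdot\sigma_y)^2$ in the Hilbert--Schmidt norm. For a field $a$ of matrices, let
\[
\mathcal Z(a)=\int\prod_{x\sim y}P(\sigma_x\cdot\sigma_y)\,e^{-\frac b2|Q_x+a_x-Q_y-a_y|^2}\prod_xe^{\mathbf h\cdot\sigma_x}\,d\sigma .
\]
Each edge factor has the form $\sum_iF_i(\sigma_x,a_x)F_i(\sigma_y,a_y)$ with real $F_i$, so the usual argument \cite{FILS} applies. Namely, cut the torus in two halves by planes bisecting edges. The Cauchy--Schwarz inequality gives $\mathcal Z(a)^2\leq\mathcal Z(a')\mathcal Z(a'')$, where $a'$ and $a''$ are obtained by reflecting one half of $a$ onto the other. The function $\mathcal Z$ attains its maximum, since it depends only on $\nabla a$ and tends to zero as $|\nabla a|\to\infty$. Take a maximizer with the fewest edges on which $\nabla a\neq0$. If there were such an edge, cutting through it would produce a maximizer with fewer. Hence $\mathcal Z(a)\leq\mathcal Z(0)$ for all $a$.

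Choose $a=-b^{-1}\big((-\Delta)^{-1}\psi\big)\Pi$, where $\Pi$ is the projection onto the $u$-coordinates. Expanding the square gives the lemma, with $N_u/(2b)$ in place of $C\Gamma$.
\end{proof}

Let $\av$ denote the average over $x\in\T$, and let $H$ denote relative entropy. For $k$ in the dual torus, viewed inside $(-\pi,\pi]^d$, put $\widehat f(k)=\av(e^{ik\cdot x}f_x)$. Let $\mathcal K_R=\{k:1/R\leq|k|<2/R\}$. The next lemma is an infrared bound for an arbitrary measure of small relative entropy.

\begin{lem}\label{IR}
Let $\nu$ be a probability measure on configurations on $\T$, and let $D=H(\nu\,|\,\mu_{\beta,\mathbf h})/|\T|$. In both cases of (\ref{cases}), the function $m_x=\nu(f_x)$ satisfies
\begin{equation}\label{smooth}
\av|\nabla m|^2\leq C\Gamma(D+\varepsilon),
\end{equation}
and for $1\leq R\leq L$,
\begin{equation}\label{band}
\sum_{k\in\mathcal K_R}\nu\big(|\widehat f(k)|^2\big)\leq C\Gamma\big(R^{-1}+R^2(D+\varepsilon)\big).
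\end{equation}
\end{lem}

\begin{proof}
We use the entropy inequality $\nu(F)\leq H(\nu\,|\,\mu')+\log\mu'(e^F)$, together with $H(\nu\,|\,\mu')\leq|\T|(D+C\varepsilon)$. Taking $F=\sum_x\psi_xf_x$ with $\psi=-c\Gamma^{-1}\Delta m$ and $c$ small gives (\ref{smooth}).

For (\ref{band}), let $\psi$ be $\sqrt\rho$ times the projection of a standard white noise onto the frequencies in $\mathcal K_R$, where $\rho=c/(\Gamma R^2)$. On these frequencies, $(-\Delta)^{-1}\leq CR^2$. For small $c$, averaging Lemma \ref{GD} over $\psi$ gives
\[
\mu'\Big(\exp\Big(\frac\rho2|\T|\sum_{k\in\mathcal K_R}|\widehat f(k)|^2\Big)\Big)\leq2^{|\mathcal K_R|}.
\]
Since $d\geq3$, we have $|\mathcal K_R|\leq C|\T|R^{-3}$. The entropy inequality completes the proof.
\end{proof}

Let $(A_\ell f)_x$ be the average of $f$ over the cube $x+\{0,\dots,\ell-1\}^d$. Then $\av(A_\ell f)^2=\sum_ka_\ell(k)|\widehat f(k)|^2$, where
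\begin{equation}\label{mult}
a_\ell(k)\leq\min\big(1,C(\ell|k|)^{-2}\big),\qquad a_\ell(k)\geq c\quad\text{for }|k|<1/\ell .
\end{equation}
For $h_u,h_v\geq0$, we write $\mathbf h=(h_u,h_v)$ for the field with $\mathbf h\cdot\sigma=h_uu^1+h_vv^1$.

\begin{lem}\label{trial}
For every $\beta$ and $h\geq0$, there are $h_u,h_v\geq0$ with $h_u^2+h_v^2=h^2$, and a translation-invariant Gibbs measure $\nu$ on $\mathbb Z^d$ with parameters $\beta$ and $(h_u,h_v)$, such that
\[
\nu\big((A_\ell w)_0^2\big)\leq C\ell^{-1}\log^2\ell\qquad\text{for all }\ell\geq2 .
\]
\end{lem}

\begin{proof}
Take an ergodic Gibbs measure with a field of length $h$, and rotate both the spins and the field by $O\in SO(N)$. The mean of $w_0$ is a continuous function of $O$ whose Haar average is zero. Since $SO(N)$ is connected, this mean vanishes for some $O$. A further transformation in $O(N_u)\times O(N_v)$ preserves $w$ and brings the field to the form $(h_u,h_v)$. Call the resulting measure $\nu$.

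Let $\nu_L$ be the marginal of $\nu$ on a cube of side $L$, identified with $\T$. The Gibbs property gives
\begin{equation}\label{surface}
H(\nu_L\,|\,\mu_{\beta,(h_u,h_v)})\leq CL^{d-1}.
\end{equation}
Let $R_*$ be a power of two. For $R=1,2,4,\dots,R_*$, apply (\ref{band}) to $\nu_L$ with $n=n_0+3\log_2R$. For the frequencies $|k|<1/R_*$, use the lower bound on $a_{R_*}$ in (\ref{mult}). Letting $L\to\infty$, we obtain
\[
\nu\big((A_\ell w)_0^2\big)\leq C\nu\big((A_{R_*}w)_0^2\big)+\frac C{\ell^2}+C\sum_{R=1,2,4,\dots}\min\Big(1,\frac{R^2}{\ell^2}\Big)\frac{\log^2(2R)}R .
\]
The first term tends to zero as $R_*\to\infty$, by the ergodic theorem. The remaining terms are at most $C\ell^{-1}\log^2\ell$.
\end{proof}

\section{The Model with a Random Anisotropy}\label{S4}
Let $\tau>0$ be smaller than a suitable constant, and put
\[
t=\tau^{24},\qquad\eta=\tau^{26},\qquad\delta=\tau^{27}.
\]
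The side length $L$ is always taken large after $\tau$ is fixed. Let $\lambda_x=\sqrt t\,\xi_x+\bar\lambda$, where the $\xi_x$ are independent standard Gaussian variables, and $\bar\lambda$ is independent of them and uniform on $[-\eta,\eta]$. For $\mathbf q=(\beta_u,\beta_v,h_u,h_v)$, consider the split ferromagnet on $\T$ with partition function
\[
Z_\lambda(\mathbf q)=\int\exp\Big(\sum_{x\sim y}(\beta_uu_x\cdot u_y+\beta_vv_x\cdot v_y)+\sum_x\big(h_uu^1_x+h_vv^1_x+\lambda_xw_x-\tfrac t2w_x^2\big)\Big)d\sigma .
\]
We write $\E$ for the average over the disorder, and $P_L(\mathbf q)=|\T|^{-1}\E\log Z_\lambda(\mathbf q)$. Averaged expectations are translation invariant.

We first show that, for a suitable direction of the field, the disorder changes the pressure by $O(\tau\delta)$.

\begin{lem}\label{cheap}
Whenever $h_u^2+h_v^2=h^2$, we have $P_L(\beta,\beta,h_u,h_v)\leq p_L(\beta,h)+\tau^{28}$. For the pair $(h_u,h_v)$ of Lemma \ref{trial}, we also have
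\[
\liminf_{L\to\infty}P_L(\beta,\beta,h_u,h_v)\geq p(\beta,h)-C\tau^{28}.
\]
\end{lem}

\begin{proof}
When $\bar\lambda=0$, the average of $Z_\lambda$ over $\xi$ equals $Z_L(\beta,(h_u,h_v))$. Shifting the mean of the Gaussian vector $\sqrt t\,\xi$ by $\bar\lambda$ has relative entropy $|\T|\bar\lambda^2/(2t)\leq|\T|\tau^{28}$. The upper bound follows from the entropy inequality applied to $\log Z_\lambda$.

For the lower bound we may set $\bar\lambda=0$, because $\log Z_\lambda$ is convex in $\bar\lambda$. Write $\mu=\mu_{\beta,(h_u,h_v)}$, and set
\[
\ell=\lceil t^{-2/5}\rceil,\qquad a=t^{2/5}\log^2(1/t),\qquad\rho=t/\sqrt a .
\]
For $0\leq t'\leq t$, define
\[
\mathcal H_{t'}=\sum_x\Big(\sqrt{t'}\,\xi_xw_x-\frac{t'}2w_x^2-\rho(A_\ell w)_x^2\Big),\qquad F(t')=|\T|^{-1}\E\log\mu(e^{\mathcal H_{t'}}).
\]
The last term of $\mathcal H_{t'}$ is non-positive, so it is enough to prove $F(t)\geq-C\tau^{28}$.

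Let $\la\cdot\ra_{t'}$ be the probability measure proportional to $e^{\mathcal H_{t'}}\mu$. Let $D_{t'}$ be its relative entropy per site with respect to $\mu$, and let $m_x=\la w_x\ra_{t'}$. Gaussian integration by parts gives $\E[\xi_xm_x]=\sqrt{t'}\,\E[\la w_x^2\ra_{t'}-m_x^2]$. Consequently,
\begin{equation}\label{Fprime}
F'(t')=-\tfrac12\E\av m^2 .
\end{equation}
Using $\nu_L$ in the entropy inequality, we get from Lemma \ref{trial} and (\ref{surface}) that $F(0)\geq-C\rho a=-Ct\sqrt a$ for large $L$. Since $|m_x|\leq1$, it follows that $F(t')\geq-Ct$. Therefore
\[
\E D_{t'}+\rho\,\E\av\la(A_\ell w)^2\ra_{t'}\leq\sqrt{t'}\,\E\av(\xi m)-F(t')\leq Ct .
\]
Both terms on the left are non-negative. The second gives $\E\av(A_\ell m)^2\leq C\sqrt a$. The first, through (\ref{smooth}) with $n=\lceil\log_2(1/t)\rceil$, gives $\E\av|\nabla m|^2\leq Ct\log^2(1/t)$. Since $\av(m-A_\ell m)^2\leq C\ell^2\av|\nabla m|^2$, we conclude that
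\[
\E\av m^2\leq Ct^{1/5}\log^2(1/t).
\]
Integrating (\ref{Fprime}) yields $F(t)\geq-Ct^{6/5}\log^2(1/t)\geq-Ct^{7/6}=-C\tau^{28}$.
\end{proof}

We now introduce the two extreme models. Let $\zeta$ be uniform on $[\tau^{28},2\tau^{28}]$ and independent of $\lambda$, and include it in the average $\E$. Let $\la\cdot\ra^\pm$ be the measures with the same disorder $\lambda$ and with parameters
\[
\mathbf q^+=(\beta+\delta,\beta,\delta,\zeta),\qquad\mathbf q^-=(\beta,\beta+\delta,\zeta,\delta).
\]
They form an ordered pair. The next two lemmas are stated for $u$. They hold equally for $v$, with the signs $+$ and $-$ exchanged.

\begin{lem}\label{edge}
For $x\sim y$, we have
\[
\E\big[\la r_x\ra^+-\la r_x\ra^-\big]\leq C\tau^{1/2},\qquad\E\big[g^+(x,y)-g^-(x,y)\big]\leq C\tau^{1/5}.
\]
\end{lem}

\begin{proof}
Let $d_x=\la w_x\ra^+-\la w_x\ra^-\geq0$. The sum $\sum_xd_x$ is the derivative in $\bar\lambda$ of $\log Z_\lambda(\mathbf q^+)-\log Z_\lambda(\mathbf q^-)$. This difference is at most $C\delta|\T|$ in absolute value. Averaging over $\bar\lambda$ gives
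\begin{equation}\label{dw}
\E d_x\leq C\delta/\eta=C\tau .
\end{equation}
Fix the disorder, and let $\mathbf E$ be the expectation in the coupling of Lemma \ref{couple}. We have $(r_x^+-r_x^-)^2\leq w_x^+-w_x^-$, so (\ref{dw}) implies the first estimate.

For the second, consider the vector field $(s^2u,-r^2v)$ on the sphere. It is the gradient of $w/2$, and its divergence is $-Nw$. Let $U^\pm_{xz}$ and $V^\pm_{xz}$ be the conditional means of $\cos(\theta_x-\theta_z)$ and $\cos(\phi_x-\phi_z)$ given $r^\pm$. Integrating by parts along this vector field at the site $x$ gives
\[
\beta\sum_{z\sim x}\mathbf E\big[(s^\pm_x)^2r^\pm_xr^\pm_zU^\pm_{xz}-(r^\pm_x)^2s^\pm_xs^\pm_zV^\pm_{xz}\big]=N\la w_x\ra^\pm+O(|\lambda_x|+t+\delta).
\]
When we subtract the two identities, the $u$-terms and the $v$-terms cannot cancel. Indeed, Lemma \ref{couple} gives
\begin{align*}
(s^+_x)^2r^+_xr^+_zU^+_{xz}-(s^-_x)^2r^-_xr^-_zU^-_{xz}&\geq(s^-_x)^2r^-_xr^-_z(U^+_{xz}-U^-_{xz})-(w^+_x-w^-_x),\\
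(r^-_x)^2s^-_xs^-_zV^-_{xz}-(r^+_x)^2s^+_xs^+_zV^+_{xz}&\geq-(w^+_x-w^-_x).
\end{align*}
Since $0\leq U^+_{xz}-U^-_{xz}\leq1$ for every $z$, we obtain
\[
\mathbf E\big[(s^-_x)^2r^-_xr^-_y(U^+_{xy}-U^-_{xy})\big]\leq C(d_x+|\lambda_x|+t+\delta).
\]
The law of $\sigma_x$ has density at most $Ce^{|\lambda_x|}$. So $\min(r_x^-,s_x^-)<a$ has probability at most $Cae^{|\lambda_x|}$, and likewise at $y$. Averaging over the disorder and using (\ref{dw}), we find
\[
\E\big[g^+(x,y)-g^-(x,y)\big]\leq C(\tau a^{-4}+a).
\]
Take $a=\tau^{1/5}$.
\end{proof}

The coupling also shows that, for any two sites,
\begin{equation}\label{uu}
0\leq\la u_x\cdot u_y\ra^+-\la u_x\cdot u_y\ra^-\leq g^+(x,y)-g^-(x,y)+\sum_{z\in\{x,y\}}2\big(\la r_z\ra^+-\la r_z\ra^-\big).
\end{equation}
Thus the two extreme models have nearly the same energy. We next show that they have nearly the same magnetization. Write $m^\pm_x=\la u^1_x\ra^\pm$, so that $m^+_x\geq m^-_x\geq0$.

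\begin{lem}\label{mag}
We have $\E[m^+_x-m^-_x]\leq C\tau^{1/120}$.
\end{lem}

\begin{proof}
Put $\ell=\lceil\tau^{-1/60}\rceil$.

\emph{Step 1: entropy.} Each measure $\la\cdot\ra^\pm$ is proportional to $e^{\mathcal H}\mu_{\beta,0}$ for an explicit $\mathcal H$. By Jensen's inequality, its relative entropy with respect to $\mu_{\beta,0}$ is at most $\la\mathcal H\ra^\pm-\mu_{\beta,0}(\mathcal H)$. By Gaussian integration by parts, the term $\sqrt t\sum_x\xi_xw_x$ contributes at most $t|\T|$ on average. All other terms are $O((t+\eta+\delta)|\T|)$. So the relative entropies per site satisfy
\begin{equation}\label{ent}
\E D^\pm\leq Ct .
\end{equation}

\emph{Step 2: block averages have small variance.} We claim that
\begin{equation}\label{pure}
\E\la|(A_\ell u)_0|^2\ra^-\leq\E(A_\ell m^-)_0^2+C/\ell .
\end{equation}
The covariances of each component of $u$ are non-negative. Moreover,
\[
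\sum_y\Cov^-(u^1_0,u^1_y)=\partial_\zeta m_0^-,\qquad\sum_y\Cov^-(u^2_0,u^2_y)=m_0^-/\zeta .
\]
The second identity is needed only if $N_u=2$, and it follows by rotating the field in the $u$-plane. The average of each sum over $\zeta$ is at most $\tau^{-28}$. Therefore
\[
S(k):=\sum_j\E\Var^-\big(\widehat{u^j}(k)\big)\leq2\tau^{-28}/|\T|\qquad\text{for all }k.
\]
Let $R_*\in[\tau^{-10},2\tau^{-10}]$ be a power of two. We use the last bound for $|k|<1/R_*$, and we use (\ref{band}) and (\ref{ent}) for the bands $\mathcal K_R$ with $R=1,2,4,\dots,R_*$. By (\ref{mult}),
\[
\sum_ka_\ell(k)S(k)\leq C\big(\tau^{-28}R_*^{-3}+\ell^{-1}+R_*^2t\big)\leq C/\ell .
\]
This is (\ref{pure}).

\emph{Step 3: comparison along a path.} Let $x,y\in\{0,\dots,\ell-1\}^d$, and join them by a path $x=z_0,\dots,z_j=y$ with $j\leq d\ell$. Put
\[
X=\sum_i|m^+_{z_i}-m^+_{z_{i-1}}|,\qquad Y=\sum_i\big(g^+(z_{i-1},z_i)-g^-(z_{i-1},z_i)\big)^{1/2}.
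\]
By (\ref{smooth}) and (\ref{ent}), $\E X\leq C\ell\sqrt t$. By Lemma \ref{edge}, $\E Y\leq C\ell\tau^{1/10}$.

Suppose first that $m^+_x\geq1/\ell$ and $X\leq1/(2\ell)$. Then (\ref{gmm}) gives $g^+(x,z_i)\geq1/(2\ell^2)$ for every $i$. The ratio $g^-(x,z_i)/g^+(x,z_i)$ equals $1$ at $i=0$. By Lemma \ref{CS}, its total variation along the path is at most $C\ell^4Y$. Hence $g^+(x,y)-g^-(x,y)\leq C\ell^4Y$. On this event, we bound $m_x^+m_y^+$ by $\la u_x\cdot u_y\ra^+$ and apply (\ref{uu}).

If $m^+_x<1/\ell$, then $m_x^+m_y^+\leq1/\ell$. Finally, the event $X>1/(2\ell)$ has probability at most $C\ell^2\sqrt t$. Altogether,
\[
\E[m^+_xm^+_y]\leq\E\la u_x\cdot u_y\ra^-+C\big(\ell^5\tau^{1/10}+\tau^{1/2}+\ell^{-1}+\ell^2\sqrt t\big)\leq\E\la u_x\cdot u_y\ra^-+C/\ell .
\]
Average this over $x$ and $y$, and apply (\ref{pure}). Since $A_\ell m^+\geq A_\ell m^-\geq0$, we get
\[
\E\big(A_\ell m^+-A_\ell m^-\big)_0^2\leq\E(A_\ell m^+)_0^2-\E(A_\ell m^-)_0^2\leq C/\ell .
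\]
The Cauchy--Schwarz inequality and translation invariance finish the proof.
\end{proof}

\section{H\"older Continuity of the Magnetization and the Energy}\label{S5}
The results of Section \ref{S4} combine into one statement about the model without disorder. Let $\kappa_0=1/3240$, so that $\delta^{\kappa_0}=\tau^{1/120}$.

\begin{lem}\label{affine}
For every $\beta$ and every $0<\delta\leq c$, there are numbers $p_0,e,m$ such that
\[
\big|p(\beta',h)-p_0-e(\beta'-\beta)-mh\big|\leq C\delta^{1+\kappa_0}\qquad\text{for all }\beta'\in[\beta,\beta+\delta],\ h\in[0,\delta].
\]
\end{lem}

\begin{proof}
Let $\mathbf q\in[\beta,\beta+\delta]^2\times[2\tau^{28},\delta]^2$. For every value of $\lambda$ and $\zeta$, both $(\mathbf q^+,\mathbf q)$ and $(\mathbf q,\mathbf q^-)$ define ordered pairs. The partial derivatives of $P_L$ are the averaged energies and magnetizations of $u$ and $v$. By Lemma \ref{couple}, each of them lies between its averages in the two extreme models.

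By Lemmas \ref{edge} and \ref{mag} and by (\ref{uu}), each partial derivative therefore varies by at most $C\tau^{1/120}$ on this box. Also, $P_L$ is $1$-Lipschitz in each field. So on $[\beta,\beta+\delta]^2\times[0,\delta]^2$, it lies within $C\delta^{1+\kappa_0}$ of an affine function with bounded coefficients and non-negative slopes in $h_u$ and $h_v$.

Pass to a subsequence of $L$ along which these coefficients converge. On the set $\beta_u=\beta_v=\beta'$, write the limiting affine function as
\[
p_0+e(\beta'-\beta)+m_uh_u+m_vh_v .
\]
Fix $\beta'$ and $h$. By Lemma \ref{cheap}, up to an error $C\delta^{1+\kappa_0}$, this function is at most $p(\beta',h)$ at every point of the quarter circle $h_u^2+h_v^2=h^2$, and at least $p(\beta',h)$ at one point of it. Its maximum on the quarter circle is $p_0+e(\beta'-\beta)+mh$, where $m=(m_u^2+m_v^2)^{1/2}$.
\end{proof}

We use the following consequence of convexity. If a convex function is within $\epsilon$ of an affine function on an interval of length $\delta$, then its one-sided derivatives on the closed middle half of the interval are within $8\epsilon/\delta$ of the slope.

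\begin{proof}[Proof of Theorem \ref{T1}]
Lemma \ref{affine} gives $M(\beta,\delta/2)-M(\beta,\delta/4)\leq C\delta^{\kappa_0}$. The function $M(\beta,\cdot)$ is right-continuous and takes values in $[0,1]$. Summing over dyadic scales, we get
\begin{equation}\label{zero}
0\leq M(\beta,h)-m^*(\beta)\leq Ch^{\kappa_0}\qquad\text{for all }h\geq0 .
\end{equation}

Next, take $h_u=h_v=h/\sqrt2>0$ in the model without disorder, and put $\Sigma_\pm=\sum_x(u_x^1\pm v_x^1)/\sqrt2$. By (\ref{signs}), $\Var\Sigma_+\leq\Var\Sigma_-$. Since $Z_L$ depends only on the length of the field, $\Var\Sigma_-=\la\Sigma_+\ra/h\leq|\T|/h$. Thus $\partial_h^2p_L\leq1/h$. Together with (\ref{zero}), this shows that for $0<h<h'$,
\[
M(\beta,h')-M(\beta,h)\leq\min\Big(\frac{h'-h}h,\ C(h')^{\kappa_0}\Big).
\]
When $h'-h\leq1$, use the first bound if $h\geq(h'-h)^{1/(1+\kappa_0)}$, and the second otherwise. It follows that $M(\beta,\cdot)$ is H\"older continuous with exponent $\kappa_1=\kappa_0/(1+\kappa_0)=1/3241$, uniformly in $\beta\in I$.

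Finally, $|p(\beta',h)-p(\beta,h)|\leq d\,|\beta'-\beta|$. For every $b>0$, convexity gives
\[
M(\beta',h)\leq\frac{p(\beta',h+b)-p(\beta',h)}b\leq M(\beta,h)+Cb^{\kappa_1}+\frac{2d\,|\beta'-\beta|}b .
\]
Take $b=|\beta'-\beta|^{1/(1+\kappa_1)}$, and exchange the roles of $\beta$ and $\beta'$. This gives H\"older continuity in $\beta$ with exponent $1/3242>\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\beta<\beta'$ be close, and put $\delta=2(\beta'-\beta)$. Apply Lemma \ref{affine} with $h=0$ on the interval $[\beta-\delta/4,\beta+3\delta/4]$. All the one-sided derivatives of $p(\cdot,0)$ at $\beta$ and $\beta'$ lie within $C\delta^{\kappa_0}$ of the same number $e$. This proves both differentiability and the H\"older bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $m^*=0$ on $(0,\beta_c)$, Theorem \ref{T1} gives $m^*(\beta_c)=0$ and the first two bounds.

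For (\ref{arm}), note that the ordered boundary condition acts as a non-negative field on $u^1=\sigma^1$. Fixing further spins to $(1,0,\dots,0)$ is the limit of infinite fields $h^u_x$. By Lemma \ref{couple}, the mean of $\sigma^1_x$ therefore increases when the domain shrinks.

Let $\Lambda=\Lambda_{\lfloor R/2\rfloor}$. For each $x\in\Lambda$, we have $\Lambda\subset x+\Lambda_R$. Hence, by Jensen's inequality, for $h>0$,
\[
h|\Lambda|\,\la\sigma^1_0\ra^{\rm ord}_{\Lambda_R,\beta}\leq\log\big\la e^{h\sum_{x\in\Lambda}\sigma^1_x}\big\ra^{\rm ord}_{\Lambda,\beta}\leq|\Lambda|\big(p(\beta,h)-p(\beta,0)\big)+CR^{d-1}.
\]
The last step holds because the log-partition function of $\Lambda$ is within $CR^{d-1}$ of $|\Lambda|\,p$, as one sees by tiling a large torus with copies of $\Lambda$. By (\ref{zero}),
\[
\la\sigma^1_0\ra^{\rm ord}_{\Lambda_R,\beta}\leq m^*(\beta)+Ch^{\kappa_0}+\frac C{hR}.
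\]
The choice $h=R^{-1/(1+\kappa_0)}$ gives (\ref{arm}).
\end{proof}

\end{document}
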